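\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=29mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Logarithmic diameter over local rings]{Logarithmic diameter for all Cayley graphs of Chevalley groups over local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\GG$ be a simple Chevalley group and $R$ an unramified regular local ring of dimension at least two, with residue field $\FF_q$ of very good characteristic $p\ge5$. We prove that every connected Cayley graph of $\GG(R/\fm^n)$ has diameter $O(\log|\GG(R/\fm^n)|)$ once $n$ exceeds a fixed power of $\log q$. The constant depends only on $\GG$ and $\dim R$, and there are no exceptional residue fields or generating sets. For almost all prime residue fields the bound holds for all $n$. Over $\FF_q[[t]]$ we obtain the exponent $1+o(1)$.
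\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The uniform expansion conjecture \cite{icm} predicts that the Cayley graphs of finite simple groups of Lie type of bounded rank are expanders for every choice of generators. A basic consequence would be that the worst-case diameter
\[
\diam\Gamma:=\max\{\diam(\Gamma,S)\mid S\text{ generates }\Gamma\}
\]
of such a group is $O(\log|\Gamma|)$. Building on the method of Bourgain and Gamburd \cite{bg}, Breuillard and Gamburd \cite{brg} proved the conjecture for $\SL_2(p)$ outside a sparse set of primes. Becker and Breuillard \cite{bb} recently did the same for all Lie types. In both papers the good primes are found by counting, and the exceptions cannot be removed. For a prescribed prime, their method yields exponential growth only up to a radius which is a small power of $\log|\Gamma|$.

The same question has long been asked for the congruence quotients $\GG(R/\fm^n)$ of a Chevalley group over a local ring. For discrete valuation rings, Gamburd and Shahshahani \cite{gs}, Dinai \cite{dinai} and Bradford \cite{brad1,brad2} used the Solovay--Kitaev procedure to obtain $\diam\Gamma\ll(\log|\Gamma|)^C$ with various exponents $C>1$. See \cite{emst} for bounds of this shape in general finite groups, and \cite{kup} for compact Lie groups. We know of no explicit infinite family of Lie type for which the exponent $1$ had been reached.

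In this paper we reach it for rings of dimension at least two. Throughout, $\GG$ is a simply connected Chevalley group scheme with irreducible root system, and $R$ is a complete regular local ring of dimension $D\geq1$ with maximal ideal $\fm$ and residue field $k=\FF_q$. We always assume that the characteristic $p$ of $k$ is at least $5$, and that $p\nmid l+1$ if $\GG$ has type $A_l$. We put
\[
\Gamma_n=\GG(R/\fm^n),\qquad\text{so that}\qquad \log|\Gamma_n|\simeq n^D\log q .
\]

\begin{thm}[logarithmic diameter]\label{main}
Let $D\ge2$, and let $R$ be $k[[x_1,\dots,x_D]]$ or $W(k)[[x_2,\dots,x_D]]$. There is $C=C(\GG,D)$ such that for all $k$ and all $n$,
\[
\diam\Gamma_n\le C\log|\Gamma_n|+C(\log q)^C .
\]
\end{thm}

Here $W(k)$ is the ring of Witt vectors. For example, all connected Cayley graphs of the groups $\SL_2(\FF_5[x,y]/(x,y)^n)$ have logarithmic diameter. So do those of $\SL_2(\ZZ[x]/(p,x)^n)$, with one constant for \emph{all} primes $p\ge5$ and all $n\ge(\log p)^C$.

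Our second result says that in dimension at least two, passing from the residue field to $R/\fm^n$ multiplies the ratio of the diameter to $\log|\Gamma|$ by at most a constant.

\begin{thm}[lifting theorem]\label{lift}
Let $D\ge2$. For every generating set $S$ of $\Gamma_n$,
\[
\diam(\Gamma_n,S)\le C(\GG,D)\,n^D\,\diam(\GG(k),S\bmod\fm).
\]
\end{thm}

By \cite[Corollary 3.2]{bb}, for every $\delta>0$ the groups $\GG(\FF_p)$ are uniformly expanding, hence of diameter $O_{\delta,\GG}(\log p)$, for all but $O_{\delta,\GG}(X^\delta)$ primes $p\le X$. So the second term in Theorem \ref{main} is almost never needed:

\begin{cor}
Let $D\ge2$ and $\delta>0$. There is a set of primes, with $O_{\delta,\GG}(X^\delta)$ elements up to $X$, such that $\diam\Gamma_n\le C(\GG,D,\delta)\log|\Gamma_n|$ for all $n$ whenever $k=\FF_p$ and $p$ is outside this set.
\end{cor}

In dimension one we fall short of a logarithmic bound, although in positive characteristic we still obtain the optimal exponent. Put
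\[
\alpha=\log2\,/\log\tfrac{1+\sqrt5}{2}=1.44\ldots
\]

\begin{thm}[dimension one]\label{one}
Let $D=1$. Then $\diam\Gamma_n\le Cn^\alpha\diam\GG(k)$, where $C=C(\GG)$. If $R=k[[t]]$, then also
\[
\diam\Gamma_n\le Cp^\alpha\, n\,e^{C\sqrt{\log n}}\,\diam\GG(k).
\]
In particular $\diam\GG(k[t]/t^n)\le n^{1+o(1)}$ for fixed $k$.
\end{thm}

\medskip
\noindent{\bf Remarks.} (a) We do not remove the exceptional primes from \cite{bb}, and we prove no uniform spectral gap. The words we construct are far from typical for the random walk, so they control the diameter but not the spectrum. What we establish without exceptions is the diameter statement, for groups that are not simple.

(b) For $n\geq(\log q)^C$, Theorem \ref{main} is optimal up to the constant. Indeed $\Gamma_n$ is generated by $D+2$ elements (two for $\GG(k)$, and then $D$ more by Section \ref{markers}), and a graph of bounded degree cannot have smaller diameter.

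(c) The role of the dimension is the following. An element congruent to $1$ modulo $\fm^a$ with a prescribed leading monomial, which we call a \emph{marker}, can be written as a word of length about $a^\alpha$. The first $a$ layers of the congruence filtration hold about $a^D$ digits. When $D\ge2$, markers are therefore cheap compared with the information that they can move around.

(d) Like the theorems of \cite{bb}, Theorem \ref{main} starts from uniform growth in infinite linear groups, which we transfer to $\Gamma_n$ in the manner of \cite[Lemma 4.5]{bb}. This gives exponential growth only up to a radius $n^c$. The new ingredient is an amplification, Proposition \ref{pack}, which extends the radius from $h$ to $h^{1+c}$ and loses only a constant factor in the rate of growth. Boundedly many applications suffice. Theorem \ref{lift} uses no arithmetic at all. It rests on a different amplification, Proposition \ref{record}, whose losses are summable over all scales.

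(e) Several ideas are borrowed. The words in Lemma \ref{fib} are due to Elkasapy \cite{elk}, following Elkasapy and Thom \cite{et}. Kuperberg \cite{kup} combined them with conjugation by coarser approximations in order to reach any exponent above $\alpha$ in compact Lie groups; Section \ref{markers} is a non-archimedean form of his scheme. Bradford \cite{brad2} used $p$-th powers in the Solovay--Kitaev procedure. The hashing arguments adapt the leftover hash lemma \cite{ill}, block sources \cite{cg} and Slepian--Wolf decoding \cite{sw}. Recording a path by lighting lamps along it goes back to Kaimanovich and Vershik \cite{kv}.

\medskip
\noindent\emph{Conventions.} The constants $C,c$, and those implicit in $\ll$, $\simeq$ and $O(\cdot)$, depend only on $\GG$ and $D$ unless a subscript is shown. The same applies to the word ``large''. In particular nothing depends on $q$ or on the generating set. We write $[g,h]=ghg^{-1}h^{-1}$.

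\section{Markers and first diameter bounds}\label{markers}

\subsection{The congruence filtration}
Fix a closed embedding $\GG\le\SL_{d_0}$ over $\ZZ$. Let $\fg$ be the Lie algebra of $\GG$ and $e$ its rank as a $\ZZ$-module. By our assumption on $p$, the algebra $\fg_k$ has trivial centre and is an absolutely irreducible $\GG(k)$-module \cite{st}. By Burnside's theorem, $\Ad\GG(k)$ spans $\End\fg_k$.

The associated graded ring of $R$ is a polynomial ring $k[x_1,\dots,x_D]$. Let $P_a=\fm^a/\fm^{a+1}$ be its space of forms of degree $a$. Let $K_a$ be the kernel of the surjection $\GG(R)\to\Gamma_a$. For $1\le a\le b\le2a$, the map $g\mapsto g-1$ identifies $K_a/K_b$ with the additive group $\fg\otimes\fm^a/\fm^b$, and conjugation with the adjoint action. The image of $v\in K_a$ in $\fg_k\otimes P_a$ is its \emph{symbol} $\sigma_a(v)$. For $v\in K_a$ and $w\in K_b$ we have $[v,w]\in K_{a+b}$ and
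\[
\sigma_{a+b}([v,w])=[\sigma_a(v),\sigma_b(w)].
\]
In particular $K_a/K_{a+1}$ is central in $K_1/K_{a+1}$.

The theorems are trivial for $n=1$, or follow from \eqref{polylog} below. So we lift the given generators and fix a finite symmetric set $S\subset\GG(R)$ which contains $1$ and generates $\Gamma_2$. A \emph{word} is an element $w$ of $\langle S\rangle$, and $|w|$ is its length. Let $T(n)$ be the least $T$ such that $S^T$ maps onto $\Gamma_n$, and put $\Delta=T(1)$. Our task is to bound $T(n)$.

\begin{lem}\label{sums}
Every $R$-linear endomorphism of $\fg_R$ is a sum of at most $4e^2$ operators $\pm\Ad g$ with $g\in\GG(R)$.
\end{lem}

\begin{proof}
Let $X$ be a long root vector and $u(s)$ the corresponding root subgroup. Since $(\ad X)^3=0$,
\[
\Ad u(s+1)-\Ad u(s)-\Ad u(1)+1=s(\ad X)^2\qquad(s\in R).
\]
The operator $(\ad X)^2$ is nonzero modulo $\fm$. So the operators $\Ad g\,(\ad X)^2\Ad g'$ span a nonzero two-sided ideal of $\End\fg_k$, which is everything. By Nakayama's lemma, $e^2$ of them form a basis of $\End\fg_R$. Any $R$-multiple of one of them is a sum of four terms of the required form.
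\end{proof}

\begin{lem}\label{orbit}
Let $1\le r\le a$ and let $v\in K_a$ be a word. Every element of the subgroup $(\End\fg_R)\cdot v$ of $K_a/K_{a+r}$ is represented by a word of length $O(T(r)+|v|)$.
\end{lem}

\begin{proof}
The action of $g$ on $K_a/K_{a+r}$ depends only on $g$ modulo $\fm^r$. Apply Lemma \ref{sums}.
\end{proof}

The Schreier generators of $\langle S\rangle\cap K_1$ have length at most $2\Delta+1$ and generate $K_1/K_2$. Choose at most $D$ of them such that the coordinates of their symbols span $P_1$. Lemma \ref{orbit} with $a=r=1$ then gives $T(2)\ll\Delta$.

\subsection{Markers}
A \emph{marker} for a nonzero form $f\in P_a$ is a word $v\in K_a$ with $\sigma_a(v)=X\otimes f$ for some nonzero $X\in\fg_k$. By Lemma \ref{orbit} with $r=1$, we can prescribe $X$ at the cost of replacing $|v|$ by $O(|v|+\Delta)$.

\begin{lem}\label{fib}
If a form $x$ has a marker of length at most $\lambda$, where $\lambda\ge\Delta$, then $x^a$ has a marker of length $O(\lambda a^\alpha)$. Every monomial of degree $a\ge1$ has a marker of length $O(\Delta a^\alpha)$.
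\end{lem}

\begin{proof}
Take a standard triple $E,F,H$ in $\fg_k$ and put $(X_0,X_1,X_2)=(H,E+F,E-F)$. The bracket of any two of these is a nonzero multiple of the third. Choose words $u_0,u_1$ of length $O(\lambda)$ with symbols $X_0\otimes x$ and $X_1\otimes x$. Set
\[
z_0=u_0^{-1}u_1,\qquad u_{j+1}=u_jz_j,\qquad z_{j+1}=u_j^{-1}z_j^{-1}.
\]
Then $|u_j|\ll2^j\lambda$ and $u_{j+2}=u_jz_ju_j^{-1}z_j^{-1}=[u_{j+1},u_j^{-1}]$. So $u_j$ is a marker for $x^{F_j}$, where $F_0=F_1=1$ and $F_{j+2}=F_{j+1}+F_j$. Its length is $O(\lambda F_j^\alpha)$.

Suppose that $v,v'$ have symbols $X\otimes f$ and $X'\otimes f'$, with $X,X'\neq0$. There is a word $g$ with $|g|\le\Delta$ and $[X,\Ad(g)X']\ne0$. Then $[v,gv'g^{-1}]$ is a marker for $ff'$ of length at most $2|v|+2|v'|+4\Delta$.

Let $c(a)$ be the least length of a marker for $x^a$, with $c(0)=0$. If $F_j$ is the largest Fibonacci number not exceeding $a$, then $a-F_j<a/2$ and $c(a)\le O(\lambda a^\alpha)+2c(a-F_j)$. As $2^{1-\alpha}<1$, induction gives $c(a)\ll\lambda a^\alpha$. Finally, each $x_i$ has a marker of length $O(\Delta)$, and a monomial is a product of at most $D$ pure powers.
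\end{proof}

In particular $T(n)\ll_n\Delta$ for every $n$.

\subsection{Filling a window}
Given $r\geq1$ and a monomial $x^\beta$, let $(x^\beta)^\flat$ be the monomial obtained by rounding each exponent down to a multiple of $r$.

\begin{lem}\label{window}
Let $N\ge(2D+1)r$, and let $\mathcal M$ be a set of monomials with degrees in $[N,N+r)$. Suppose that each monomial in $\mathcal M^\flat$ has a marker of length at most $\mu$. Then the abelian group $K_{N-Dr}/K_{N+r}$ has a subgroup $U$ such that:
\begin{enumerate}
\item for all $x^\beta\in\mathcal M$ and $X\in\fg_k$, the group $U$ contains an element of $K_{|\beta|}/K_{N+r}$ with symbol $X\otimes x^\beta$;
\item each element of $U$ is represented by a word of length $O\big(|\mathcal M^\flat|\,(T((D+1)r)+\mu)\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $f\in\mathcal M^\flat$ has degree in $(N-Dr,N+r)$. Let $v_f$ be its marker, and let $U$ be the sum of the groups $(\End\fg_R)\cdot v_f$. Lemma \ref{orbit} gives (2). For (1), take $f=(x^\beta)^\flat$. Apply to $v_f$ an endomorphism which sends the direction of its symbol to $X$, multiplied by a lift of $x^\beta/f$.
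\end{proof}

If $\mathcal M$ consists of all monomials in the window, then $U\supset K_N/K_{N+r}$ and $|\mathcal M^\flat|\ll(N/r)^{D-1}$. Summing over windows, we get for $n\ge r$
\begin{equation}\label{lossy}
T(n)\ll(n/r)^D\big(T((2D+1)r)+\mu\big),
\end{equation}
where $\mu$ bounds the lengths of markers for those $r$-th powers of monomials that have degree at most $2n$.

\begin{cor}\label{apriori}
If $\gamma>D$ and $\gamma\ge\alpha$, then $T(n)\ll_\gamma\Delta n^\gamma$. If $D\ge2$, every element of $K_a/K_{a+1}$ is represented by a word of length $O(\Delta a^{D-1/5})$.
\end{cor}

\begin{proof}
Apply \eqref{lossy} with $r=\lceil n/L\rceil$ and $n\ge L$. This gives
\[
T(n)\le CL^D\big(T(\lfloor(4D+2)n/L\rfloor)+\Delta n^\alpha\big).
\]
If $L$ is so large that $CL^D((4D+2)/L)^\gamma\le1/2$, the first claim follows by induction.

For the second we may assume that $a$ is large. Apply Lemma \ref{window} with $N=a$ and $r=\lceil a^{3/4}\rceil$, and use the first claim with $\gamma=D+1/15$. As $\alpha<3D/4$, the resulting length is $O(\Delta a^{(D-1)/4+3\gamma/4})=O(\Delta a^{D-1/5})$.
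\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
The first bound is Corollary \ref{apriori} with $\gamma=\alpha$.

Let $R=k[[t]]$, and let $u$ be a word of length $O(\Delta)$ with symbol $H\otimes t$, where $H$ is a coroot. As a matrix, $H$ is diagonalizable with eigenvalues in $\FF_p$. So if $r$ is a power of $p$, then $u^r=1+(u-1)^r$ has symbol $H\otimes t^r$. By Lemma \ref{fib}, $t^{jr}$ has a marker of length $O(\Delta rj^\alpha)$.

Put $\tau(n)=T(n)/(\Delta n)$ and fix $J\geq6$. For $n\ge J$, choose a power $r$ of $p$ with $J\le n/r<pJ$. Then \eqref{lossy} gives $\tau(n)\le C(\tau(3r)+(pJ)^\alpha)$, and $3r\le3n/J$. For $n<J$ we have $\tau(n)\ll J^\alpha$. Hence $\tau(n)\le C^{2+\log n/\log(J/3)}(pJ)^\alpha$. Take $J=6e^{\sqrt{\log n}}$.
\end{proof}

\subsection{Multiplying digits by forms}
From now on $D\ge2$. The next lemma shifts the digits of a word to greater depth, and multiplies them by a matrix of forms of our choice.

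\begin{lem}\label{gadget}
Let $a_1,\dots,a_J\in[1,a]$ and $M_j\in\End(\fg_k)\otimes P_{a_j}$. There is a map $Y$ from $J$-tuples of words in $K_1$ to words in $K_{1+\min a_j}$ such that
\[
|Y(w)|\ll J\big(\max_j|w_j|+\Delta a^{D-1/5}\big)
\]
and the following holds for every $d$. If $w_j\equiv w_j'\bmod\fm^{d-a_j}$ for all $j$ with $a_j<d$, then $Y(w)^{-1}Y(w')\in K_d$ and
\begin{equation}\label{symb}
\sigma_d\big(Y(w)^{-1}Y(w')\big)=\sum_{j:\,a_j<d}M_j\,\sigma_{d-a_j}(w_j^{-1}w_j').
\end{equation}
\end{lem}

\begin{proof}
The operators $\delta\mapsto\Ad(g)[\delta,X]$, with $g\in\GG(k)$ and $X\in\fg_k$, span a left ideal of $\End\fg_k$. Their common kernel is the centre, which is zero, so they span $\End\fg_k$. Choose a basis $E_1,\dots,E_{e^2}$ among them, where $E_t$ corresponds to $(g_t,X_t)$. Lift each $g_t$ to a word of length at most $\Delta$.

Write $M_j=\sum_tE_t\otimes f_{jt}$. By Corollary \ref{apriori} there are words $v_{jt}\in K_{a_j}$ of length $O(\Delta a^{D-1/5})$ with symbols $X_t\otimes f_{jt}$. Put
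\[
Y(w)=\prod_j\prod_tg_t[w_j,v_{jt}]g_t^{-1}.
\]
The factors with $a_j\ge d$ lie in $K_{d+1}$. For the others we use the identity $[wz,v]=w[z,v]w^{-1}\cdot[w,v]$ with $z=w_j^{-1}w_j'$. It shows that the factor $(j,t)$ changes by an element of $K_d$ with symbol $f_{jt}E_t\sigma_{d-a_j}(z)$. These changes add up, because $K_d/K_{d+1}$ is central in $K_1/K_{d+1}$.
\end{proof}

\section{From growth to diameter}

A finite set $A$ of words in $K_1$ is \emph{$n$-separated} if its elements are distinct modulo $\fm^n$. We write $\ell(A)$ for the largest length of an element of $A$. Put $\zeta=1/(40D)$.

The following criterion reduces both main theorems to the construction of large separated sets. These sets are allowed to be much smaller than $\Gamma_n$, provided that their words are about as short as their number permits.

\begin{prop}\label{criterion}
Let $B,N_0\ge1$ with $\Delta\le BN_0^{1/10}$. Suppose that for every integer $N\ge N_0$ there is an $n$-separated set $A$ with
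\[
n\le N^{1-\zeta},\qquad\log_q|A|\ge N^{D-1/10},\qquad\ell(A)\le B\log_q|A|.
\]
Then $T(m)\ll Bm^D+\Delta N_0\,m^{D-1/2}$ for all $m\geq1$.
\end{prop}

\begin{proof}
Let $L\ge2D+1$ be an integer, to be chosen at the end. We first prove that if $N\ge N_0$ is large in terms of $L$, and $Lr\le N\le2Lr$, then
\begin{equation}\label{step}
T(N+r)\le T(N)+CL^{D-2}\,T((D+1)r)+O_L(BN^D).
\end{equation}
Take $A$ and $n$ as in the hypothesis and put $h=\log_q|A|$. Then $n\le r$ and $h\ll n^D$.

\medskip
{\bf Step 1: A regular tree.}
The classes of elements of $A$ modulo $\fm^i$ form level $i$ of a rooted tree, for $1\le i\le n$. A vertex of level $i$ has at most $q^{e\dim P_i}$ children. For $i=n-1,\dots,1$ in turn, sort the vertices of level $i$ by the dyadic size of their number of children. Keep the class that carries the most leaves, and delete children until all the remaining vertices have the same number $q^{b_i}$ of them.

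Each round loses a factor $O(n^{D-1}\log q)$. We are left with a subset $A'$ for which
\[
\sum_ib_i\ge h-O(n\log n)\ge h/2,\qquad 0\le b_i\ll n^{D-1}.
\]
Put $b_i=0$ for $i\notin[1,n)$.

\medskip
{\bf Step 2: Spreading the digits.}
Let $H=e\dim P_{2N}\simeq N^{D-1}$ and $J=\lceil16Hr/h\rceil$, so that $Jh\ll N^D$. Choose integers $a_1,\dots,a_J$ independently and uniformly in $[N-n,N+r)$. For $d\in[N,N+r)$, the sum $\sum_jb_{d-a_j}$ has mean at least $Jh/(4r)\ge4H$, and its terms are $O(n^{D-1})$. By Chernoff's inequality it is less than $2H$ with probability at most $\exp(-cN^\zeta)$. We may therefore fix the $a_j$ so that
\begin{equation}\label{even}
\sum_jb_{d-a_j}\ge2H\qquad(N\le d<N+r).
\end{equation}

\medskip
{\bf Step 3: Removing the boundary.}
Call a monomial \emph{interior} if all its exponents are at least $r$. Let $\mathcal M$ be the set of non-interior monomials with degree in $[N,N+r)$. Every element of $\mathcal M^\flat$ has a zero exponent, so $|\mathcal M^\flat|\ll L^{D-2}$.

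Let $U$ be given by Lemma \ref{window}. Put $Q=(K_{N-Dr}/K_{N+r})/U$, written additively, and let $Q_d$ be the image of $K_d$ in $Q$. For $N\le d<N+r$, the group $Q_d/Q_{d+1}$ is a quotient of $\fg_k\otimes P_d^\circ$, where $P_d^\circ$ is $P_d$ modulo the span of the non-interior monomials. In particular $|Q_d/Q_{d+1}|\le q^H$.

If $u$ is a nonzero form of degree $i<n$, then multiplication by $u$ maps $P_{d-i}$ onto $P_d^\circ$. Indeed the lexicographic leading monomial of $u$ divides every interior monomial, so the claim follows by triangularity. Consequently, if $\delta\in\fg_k\otimes P_i$ is nonzero and $M$ is uniform in $\End(\fg_k)\otimes P_{d-i}$, then $M\delta$ is uniform in $Q_d/Q_{d+1}$.

\medskip
{\bf Step 4: Hashing.}
Choose $M_j\in\End(\fg_k)\otimes P_{a_j}$ independently and uniformly, and let $Y$ be the map of Lemma \ref{gadget}. Let $w_1,\dots,w_J$ be independent and uniform in $A'$. We view $Y=Y(w)$ as a random element of $Q$.

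Fix $d\in[N,N+r)$ and condition on the classes of the $w_j$ modulo $\fm^{d-a_j}$, for all $j$ with $a_j<d$. This determines $w_j$ if $d-a_j\ge n$. By \eqref{symb}, modulo $Q_{d+1}$ the element $Y$ is then a constant plus $\sum_jM_j\delta_j$, where $j$ runs over the indices with $1\le d-a_j<n$. By \eqref{even}, the tuple $(\delta_j)$ is uniform on a set of at least $q^{2H}$ elements, and this set does not depend on $M=(M_j)$.

By Step 3, two distinct tuples have the same image in $Q_d/Q_{d+1}$ with probability exactly $|Q_d/Q_{d+1}|^{-1}$ over $M$. So, on average over $M$, the collision probability of $\sum_jM_j\delta_j$ is at most $|Q_d/Q_{d+1}|^{-1}+q^{-2H}$. By the Cauchy--Schwarz inequality, its average distance from the uniform law in total variation is at most $q^{-H/2}$.

Let $u_d$ be uniform in $Q_d$ and independent of $w$. We have shown that the laws of $Y+u_{d+1}$ and $Y+u_d$ are at distance at most $q^{-H/2}$, on average over $M$. Now $u_{N+r}=0$ and $rq^{-H/2}<1/2$. Hence for some $M$, the laws of $Y$ and $Y+u_N$ are at distance less than $1/2$. The values of $Y$ then fill more than half of some coset of $Q_N$. So every element of $Q_N$ is a difference of two values of $Y$.

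Thus every element of $K_N/K_{N+r}$ is a difference of two values of $Y$ plus an element of $U$. The values of $Y$ have length
\[
\ll J\big(Bh+\Delta N^{D-1/5}\big)\ll JBh\ll BN^D,
\]
since $\Delta\le BN^{1/10}$. The elements of $U$ have length $O(L^{D-2}(T((D+1)r)+\Delta N^\alpha))$. This proves \eqref{step}.

\medskip
{\bf Step 5: Induction.}
Let $m\ge N_1:=C_LN_0$, with $C_L$ large in terms of $L$, and put $r=\lceil m/(2L)\rceil$. Then $m/2\le Lr\le0.6m$. Applying \eqref{step} $L$ times, we get
\[
T(m)\le T(Lr)+CL^{D-1}T((D+1)r)+O_L(Bm^D).
\]
For $\gamma\in\{D-\frac12,D\}$ we have
\[
(Lr)^\gamma+CL^{D-1}((D+1)r)^\gamma\le\big(0.6^{3/2}+C(D+1)^DL^{-1/2}\big)m^\gamma\le\tfrac23m^\gamma,
\]
once $L$ is fixed large enough. For $m<N_1$, Corollary \ref{apriori} gives $T(m)\ll\Delta m^{D+1/2}\ll\Delta N_0m^{D-1/2}$. The proposition follows by induction on $m$.
\end{proof}

\section{Proof of the lifting theorem}

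The words of Lemma \ref{gadget} use each $w_j$ several times, so they lose a constant factor in length. We cannot afford this at unboundedly many scales. In the next construction each $w_j$ occurs exactly once.

\begin{prop}\label{record}
Let $A$ be $n$-separated, let $\nu\ge2$, and let $\lambda$ be a large multiple of $\nu$. There are an integer $J\gg\lambda^D/\nu$ and a $2\lambda n$-separated set $A'$ with
\[
\log|A'|\ge(1-1/\nu)\,J\log|A|,\qquad\ell(A')\le J\big(\ell(A)+C\Delta(\lambda n)^\alpha\big).
\]
\end{prop}

\begin{proof}
Put $J=(\lambda/\nu)\lfloor\lambda^{D-1}/(e(D-1)!)\rfloor$. Let $w_1,\dots,w_J$ be independent and uniform in $A$, and write $Z_j=w_1\cdots w_j$ and $Z=Z_J$. We denote Shannon entropy by $\mathsf H$.

Cut $[\lambda n,2\lambda n]$ into $\nu$ intervals of equal length. Since $\mathsf H(Z)\le J\log|A|$, the chain rule shows that one of these intervals, say $[N,N']$, satisfies
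\begin{equation}\label{band}
\mathsf H\big(Z\bmod\fm^{N'}\,\big|\,Z\bmod\fm^N\big)\le\nu^{-1}J\log|A|.
\end{equation}
There are $\lambda/\nu$ multiples of $n$ in $[N,N')$. Each is the degree of at least $\lambda^{D-1}/(D-1)!$ monomials that are $n$-th powers. So we can choose distinct such monomials $f_{js}$, for $1\le j\le J$ and $1\le s\le e$, with $\deg f_{js}=a_j$ and
\[
N\le a_1\le\dots\le a_J\le N'-n.
\]
Let $X_1,\dots,X_e$ be a basis of $\fg_k$. By Lemma \ref{fib} there are words $v_j\in K_{a_j}$ of length $O(\Delta(\lambda n)^\alpha)$ with symbols $\sum_sX_s\otimes f_{js}$. Put
\[
W=w_1v_1w_2v_2\cdots w_Jv_J=VZ,\qquad\text{where }V=\prod_{j=1}^JZ_jv_jZ_j^{-1}\in K_N.
\]

We claim that $V\bmod\fm^{N'}$ determines $(w_1,\dots,w_J)$. Let $(w_j')$ be a different tuple, and let $j_0$ be the first index with $w_j\ne w_j'$. Let $i_j\le\infty$ be maximal with $Z_j^{-1}Z_j'\in K_{i_j}$, and if $i_j<\infty$ let $\delta_j\ne0$ be the symbol of this element. We have $i_j=\infty$ for $j<j_0$, and $i_{j_0}<n$. Put $d=\min_j(a_j+i_j)$. Then $d<a_{j_0}+n\le N'$. Since the $a_j$ are nondecreasing, every $j$ that attains the minimum has $i_j<n$. Now $V^{-1}V'\in K_d$, and its symbol is
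\[
\sum_{j:\,a_j+i_j=d}\ \sum_s\,f_{js}\,[\delta_j,X_s].
\]
The $f_{js}$ are distinct $n$-th powers and the $\delta_j$ have degree less than $n$. So the terms of this sum involve disjoint sets of monomials. Some term is nonzero because $\fg_k$ has trivial centre. This proves the claim.

It follows that $W$ and $Z$, taken modulo $\fm^{N'}$, together determine the tuple. As $W\equiv Z\bmod\fm^N$, we get
\[
J\log|A|\le\mathsf H\big(W\bmod\fm^{N'}\big)+\mathsf H\big(Z\bmod\fm^{N'}\,\big|\,Z\bmod\fm^N\big).
\]
By \eqref{band}, $W$ takes at least $|A|^{(1-1/\nu)J}$ values modulo $\fm^{N'}$. Let $A'$ contain one word for each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
Let $n_0=2$, and let $A_0$ be a set of representatives of $K_1/K_2$ of length $O(\Delta)$. Apply Proposition \ref{record} repeatedly with
\[
\nu_i=(i+2)^2,\qquad\lambda_i=(C_1\nu_i)^{40},
\]
where $C_1$ is a large integer. We obtain $n_i$-separated sets $A_i$, with $n_{i+1}=2\lambda_in_i$. Write $h_i=\log_q|A_i|$ and $\ell_i=\ell(A_i)$.

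Since $\lambda_i^{1/40}=C_1\nu_i$, we have $h_{i+1}\ge(2\lambda_i)^{D-1/40}h_i$. Hence $h_i\ge(n_i/2)^{D-1/40}$. Moreover
\[
\frac{\ell_{i+1}}{h_{i+1}}\le\Big(1-\frac1{\nu_i}\Big)^{-1}\Big(\frac{\ell_i}{h_i}+C\Delta\frac{(\lambda_in_i)^\alpha}{h_i}\Big).
\]
The product $\prod_i(1-1/\nu_i)$ equals $1/2$. The series $\sum_i(\lambda_in_i)^\alpha/h_i$ is bounded, because $\alpha<D-1/40$, $n_i\ge2^i$, and $\lambda_i$ is polynomial in $i$. So $\ell_i\ll\Delta h_i$ for all $i$.

Given a large $N$, take the largest $i$ with $n_i\le N^{1-\zeta}$. Then $n_i\ge N^{1-2\zeta}$, and so $h_i\ge N^{D-1/10}$. Proposition \ref{criterion} applies with $B=C\Delta$ and $N_0=O(1)$, and gives $T(m)\ll\Delta m^D$.
\end{proof}

\section{Proof of the logarithmic diameter theorem}

Let $R$ be as in Theorem \ref{main}. Then there is a surjection $R\to k[[t]]$. To free the rate of growth from its dependence on $\Delta$, we use the following three results.

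\begin{enumerate}
\item[(i)] The strong Tits alternative \cite[Theorem 1.1]{tits}. There is $N_T=N_T(d_0)$ with the following property. If a finite symmetric set containing $1$ generates a subgroup of $\mathrm{GL}_{d_0}$, over any field, that is not virtually solvable, then its $N_T$-th power contains a free pair.
\item[(ii)] The effective Nullstellensatz \cite{kollar}. Suppose that an ideal in a polynomial ring in $\nu$ variables over an algebraically closed field is generated in degrees at most $b$, where $b\ge3$. If $F$ vanishes on its zero set, then $F^{b^\nu}$ lies in the ideal.
\item[(iii)] The polylogarithmic bound that follows from the product theorem \cite{bgt,ps}:
\begin{equation}\label{polylog}
\diam\GG(k)\ll(\log q)^{O(1)}.
\end{equation}
\end{enumerate}

\medskip
{\bf Step 1: Growth up to a small power of $n$.}

\begin{prop}\label{source}
There is an integer $C_0$ such that for every integer $m\ge C_0\log q$, there is an $m^{C_0}$-separated set $A$ with $\ell(A)\ll m$ and $\log|A|\gg m$.
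\end{prop}

\begin{proof}
We work with images in $\GG(k[[t]])$. The spans of $\Ad(S^j)\bmod t$ increase strictly until they fill $\End\fg_k$. So there are $g_1,\dots,g_{e^2}\in S^{e^2}$ whose adjoints form a basis modulo $t$.

We claim that for some $g_0\in S^{2e^2+1}$, the coefficient of $t$ in $\tr\Ad g_0$ is nonzero. Suppose not, and work modulo $t^2$. For $s\in S$, the coordinates of $\Ad(sg_i)$ in the basis $(\Ad g_j)$ solve an invertible linear system with entries $\tr\Ad(g_jg_l)$ and $\tr\Ad(sg_ig_l)$. These entries lie in $k$, so the coordinates do too. Hence the $k$-span of the $\Ad g_j$ is stable under left multiplication by $\Ad\GG(k[t]/t^2)$. This span injects modulo $t$. So the kernel of $\GG(k[t]/t^2)\to\GG(k)$ acts trivially on $\fg\otimes k[t]/t^2$, which is false.

For a tuple $\gamma=(\gamma_0,\dots,\gamma_{e^2})$ in $\GG$, put $\tau(\gamma)=\tr\Ad\gamma_0$. Let $\Phi(\gamma)$ be the determinant of $\Ad\gamma_1,\dots,\Ad\gamma_{e^2}$, viewed as vectors in $\End\fg$. Suppose that $\gamma$ is defined over a field of characteristic $p$, that $\Phi(\gamma)\ne0$, and that $\tau(\gamma)$ is transcendental over $\FF_p$. Then $\langle\gamma\rangle$ is infinite. The Lie algebra of its Zariski closure is a nonzero invariant subspace of $\fg$, and hence is all of $\fg$. So $\langle\gamma\rangle$ is Zariski-dense. By (i), its ball of radius $m$ has at least $2^{\lfloor m/N_T\rfloor}$ elements.

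Now suppose that the ball of radius $m$ for the tuple $g=(g_0,\dots,g_{e^2})$ has fewer than $2^{\lfloor m/N_T\rfloor}$ elements modulo $t^n$. Consider polynomials over $\bar k$ in the entries of $\gamma$ and one more variable $z$. Let $I$ be the ideal generated by the equations of $\GG$ for each $\gamma_i$, by $z\Phi-1$, and by the entries of $w(\gamma)-w'(\gamma)$. Here $w,w'$ run over all pairs of formal words of length at most $m$ that agree at $g$ modulo $t^n$. There are $\nu=O(1)$ variables, and the generators have degree at most $b=O(m)$.

By B\'ezout's inequality, the zero set of $I$ has at most $b^\nu$ irreducible components. The previous paragraph, applied to their generic points, shows that $\tau$ is constant on each of them. So there is a nonzero $F\in\bar k[X]$ of degree at most $b^\nu$ such that $F(\tau)$ vanishes on this set. By (ii), $F(\tau)^{b^\nu}\in I$.

As $\Phi(g)$ is a unit, $(g,\Phi(g)^{-1})$ is a zero of $I$ in $\bar k[t]/t^n$. Hence $t^n$ divides $F(\tau(g))^{b^\nu}$. But the linear coefficient of $\tau(g)$ is nonzero, so $F(\tau(g))$ has order at most $\deg F$ in $t$. Therefore $n\le b^{2\nu}$.

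So if $C_0$ is large, there are $2^{\lfloor m/N_T\rfloor}$ words of length $O(m)$ that are distinct modulo $\fm^{m^{C_0}}$. Keep those in the most popular class modulo $\fm$, and multiply them by the inverse of one of them. This loses a factor at most $|\GG(k)|\le q^{O(1)}$.
\end{proof}

\medskip
{\bf Step 2: Amplification.}
The set just obtained is extremely sparse, and we have no control over the depths at which its elements differ. We superpose many copies of it, after shifting each copy by a random depth and multiplying it by a random form. It is essential that the shifts may be far smaller than $n$, since long shifts are too expensive.

\begin{prop}\label{pack}
Let $A$ be $n$-separated and put $h=\log|A|$. Let $\rho,J\ge1$ be integers and put $s=\log(|P_\rho|-1)$. Suppose that
\[
6\le Jh\le\rho s/32,\qquad s\ge16\log\big(J(n+2\rho)+1\big).
\]
Then there is an $(n+2\rho)$-separated set $A'$ with
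\[
\log|A'|\ge Jh/4,\qquad\ell(A')\ll J\big(\ell(A)+\Delta\rho^{D-1/5}\big).
\]
\end{prop}

\begin{proof}
Choose integers $a_1,\dots,a_J$ independently and uniformly in $[\rho,2\rho)$. Then choose nonzero forms $f_j\in P_{a_j}$ independently and uniformly. Let $Y$ be the map of Lemma \ref{gadget} for the scalar matrices $M_j=f_j$. We show that for some choice, $Y$ takes at least $\exp(Jh/4)$ values on $A^J$ modulo $\fm^{n+2\rho}$.

For $w\in A$ and $1\le i<n$, the \emph{$i$-th digit} of $w$ is its class modulo $\fm^{i+1}$, viewed as a refinement of its class modulo $\fm^i$. Its \emph{weight} is
\[
b_i(w)=\log\frac{|A\cap wK_i|}{|A\cap wK_{i+1}|}.
\]
Thus the digit has conditional probability $\exp(-b_i(w))$ under the uniform law on $A$, and $\sum_ib_i(w)=h$. Put $b_i(w)=0$ for other $i$.

In a tuple $(w_1,\dots,w_J)\in A^J$, we assign the $i$-th digit of $w_j$ to the \emph{layer} $d=i+a_j$. Then $d<n+2\rho$. By \eqref{symb}, the digits in layers below $d$ determine $Y$ modulo $\fm^d$. Given these digits, two choices of the digits in layer $d$ give the same $Y$ modulo $\fm^{d+1}$ exactly when
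\begin{equation}\label{coll}
\sum_jf_j\delta_j=0,
\end{equation}
where $\delta_j\in\fg_k\otimes P_{d-a_j}$ is the difference of the two choices for $w_j$.

Call a layer \emph{light} if its total weight is at most $s/2$, and \emph{heavy} otherwise. Call a digit \emph{crowded} if the other digits in its layer have total weight more than $s/4$. A layer with two uncrowded digits is light. Call the tuple \emph{good} if:
\begin{enumerate}
\item its crowded digits have total weight at most $Jh/2$;
\item in each light layer, given the lower layers, no other choice of digits with conditional probability at least $\exp(-s/2)$ satisfies \eqref{coll}.
\end{enumerate}

Fix a tuple. For any given digit, the other digits in its layer have expected total weight at most $Jh/\rho\le s/32$. So it is crowded with probability at most $1/8$. By Markov's inequality, (1) fails with probability at most $1/4$. In (2) there are at most $\exp(s/2)$ competitors in each layer. Each of them has some $\delta_j\ne0$, so \eqref{coll} determines $f_j$ from the other forms and has probability at most $\exp(-s)$. Hence (2) fails with probability at most $(n+2\rho)\exp(-s/2)\le1/4$. We may therefore fix the $a_j$ and $f_j$ so that at least half of the tuples are good.

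A tuple has at most $2Jh/s$ heavy layers. In each of them select one digit such that all the others are crowded. The \emph{pattern} of the tuple is the list of its heavy layers, together with the index $j$ of each selected digit. The number of possible patterns is at most
\[
\big(J(n+2\rho)+1\big)^{2Jh/s}\le\exp(Jh/8).
\]

Given a pattern and a value of $Y$ modulo $\fm^{n+2\rho}$, we try to recover the tuple layer by layer with the following random procedure. In a light layer, take any choice of digits that matches $Y$ and has conditional probability at least $\exp(-s/2)$. In a heavy layer, draw the unselected digits according to their conditional probabilities, and then solve for the selected digit. There is at most one solution, since multiplication by $f_j$ is injective. If a step is impossible, stop.

A good tuple with the given pattern and value is recovered with probability at least $\exp(-Jh/2)$, by (1) and (2). So there are at most $\exp(Jh/2)$ such tuples. The number of values of $Y$ is therefore at least
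\[
\tfrac12\exp\big(Jh-Jh/2-Jh/8\big)\ge\exp(Jh/4).\qedhere
\]
\end{proof}

\medskip
{\bf Step 3: End of the proof.}
We verify the hypothesis of Proposition \ref{criterion} with $B=C\log q$. Put
\[
\theta_i=(1-2\zeta)\Big(\frac{D-1/6}{D}\Big)^{I-i}\qquad(0\le i\le I),
\]
where $I=O(1)$ is chosen so that $2D\theta_0C_0\le1/2$. Let $N_0=(2\Delta\log q)^{C_1}$ with $C_1$ large. Let $N\ge N_0$ and put $\rho_i=\lfloor N^{\theta_i}\rfloor$. We construct $n_i$-separated sets $A_i$ with
\begin{equation}\label{inv}
\log|A_i|\simeq\rho_i^D\log q,\qquad\ell(A_i)\ll\rho_i^D\log q,\qquad n_i\le N^{1/2}+2(\rho_1+\dots+\rho_i).
\end{equation}
Since $I$ is bounded, the implied constants may depend on $i$. The upper bound on $|A_i|$ can always be arranged by discarding elements.

For $i=0$, apply Proposition \ref{source} with $m=\lceil\rho_0^D\log q\rceil\le N^{2D\theta_0}$.

Given $A_i$, apply Proposition \ref{pack} with $\rho=\rho_{i+1}$. Then $s\simeq\rho^{D-1}\log q$, and we take
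\[
J=\Big\lfloor\frac{\rho s}{32\log|A_i|}\Big\rfloor\simeq(\rho_{i+1}/\rho_i)^D.
\]
The condition on $s$ holds because $s\gg N^{\theta_0}$, whereas $J$, $n_i$ and $\rho$ are $N^{O(1)}$. We have $\Delta\le N^{\theta_0/30}$ and $\theta_{i+1}(D-1/6)=\theta_iD$, so that
\[
\Delta\rho_{i+1}^{D-1/5}\ll\rho_i^D.
\]
The resulting set $A_{i+1}$ therefore satisfies \eqref{inv}.

For $i=I$ we obtain $n_I\le N^{1-\zeta}$, $\log_q|A_I|\gg N^{D-1/20}$ and $\ell(A_I)\ll\log|A_I|$. So Proposition \ref{criterion} applies and gives
\[
T(n)\ll n^D\log q+\Delta N_0\,n^{D-1/2}\ll n^D\log q+(\Delta N_0)^{2D}.
\]
By \eqref{polylog}, the last term is $O((\log q)^{O(1)})$. This proves Theorem \ref{main}.\qed

\begin{thebibliography}{99}

\bibitem{bb} O. Becker and E. Breuillard, \emph{Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.

\bibitem{bg} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\FF_p)$}, Ann. of Math. \textbf{167} (2008).

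\bibitem{brad1} H. Bradford, \emph{New uniform diameter bounds in pro-$p$ groups}, Groups Geom. Dyn. \textbf{12} (2018).

\bibitem{brad2} H. Bradford, \emph{Navigating directed Cayley graphs of small diameter: a potent Solovay--Kitaev procedure}, Internat. J. Algebra Comput. \textbf{29} (2019).

\bibitem{tits} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.

\bibitem{icm} E. Breuillard, \emph{Diophantine geometry and uniform growth of finite and infinite groups}, Proc. ICM Seoul (2014).

\bibitem{brg} E. Breuillard and A. Gamburd, \emph{Strong uniform expansion in $\SL(2,p)$}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem{bgt} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem{cg} B. Chor and O. Goldreich, \emph{Unbiased bits from sources of weak randomness and probabilistic communication complexity}, SIAM J. Comput. \textbf{17} (1988).

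\bibitem{dinai} O. Dinai, \emph{Diameters of Chevalley groups over local rings}, Arch. Math. \textbf{99} (2012).

\bibitem{emst} S. Eberhard, E. Maini, L. Sabatini and G. Tracey, \emph{Diameter bounds for arbitrary finite groups and applications}, arXiv:2604.15303.

\bibitem{elk} A. Elkasapy, \emph{A new construction for the shortest non-trivial element in the lower central series}, arXiv:1610.09725.

\bibitem{et} A. Elkasapy and A. Thom, \emph{On the length of the shortest non-trivial element in the derived and the lower central series}, J. Group Theory \textbf{18} (2015).

\bibitem{gs} A. Gamburd and M. Shahshahani, \emph{Uniform diameter bounds for some families of Cayley graphs}, Int. Math. Res. Not. (2004).

\bibitem{ill} R. Impagliazzo, L. Levin and M. Luby, \emph{Pseudo-random generation from one-way functions}, Proc. 21st STOC (1989).

\bibitem{kv} V. Kaimanovich and A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983).

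\bibitem{kollar} J. Koll\'ar, \emph{Sharp effective Nullstellensatz}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem{kup} G. Kuperberg, \emph{Breaking the cubic barrier in the Solovay--Kitaev algorithm}, arXiv:2306.13158.

\bibitem{ps} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem{sw} D. Slepian and J. Wolf, \emph{Noiseless coding of correlated information sources}, IEEE Trans. Inform. Theory \textbf{19} (1973).

\bibitem{st} R. Steinberg, \emph{Automorphisms of classical Lie algebras}, Pacific J. Math. \textbf{11} (1961); \emph{Representations of algebraic groups}, Nagoya Math. J. \textbf{22} (1963).

\end{thebibliography}
\end{document}
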